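# Anytime reliability above the cutoff rate: the random-coding exponent with bounded moments of computation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tracking or stabilizing an unstable linear system across a noisy link requires an anytime code, whose error probability falls exponentially with delay. Random tree codes attain Gallager's exponent $E_r(R)$, but sequential decoding makes them affordable only below the cutoff rate. Plants with many unstable modes can need rates above it.

This paper removes the cutoff-rate restriction with no loss of exponent. On every discrete memoryless channel and at every rate $R$ below capacity, any reliability below $E_r(R)$ is attained without feedback. The encoder makes $O(\log^3 t)$ operations at time $t$. The decoder makes $O(\log^3 t)$ operations times a random factor, and any prescribed moment of that factor is bounded uniformly in time. For output-symmetric channels above the critical rate, no feedback-free code of any complexity has a larger exponent. The main tool is a one-sided test for interleaved Reed–Solomon codes over a fixed prime field. It discards wrong hypotheses almost as often as exhaustive search does.

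**Index terms:** anytime decoding, control over noisy channels, cutoff rate, reliability functions, list recovery.

## I. Introduction

Sahai and Mitter showed that controlling an unstable plant over a noisy link is a problem of delay-universal communication [1], [2]. The unstable eigenvalues set the message rate. Together with the moment to be kept finite, they also set the exponent at which errors must decay with delay. A code with too small an exponent therefore fails to keep that moment finite.

Without feedback, infinite random tree codes attain the random-coding exponent $E_r(R)$ under maximum-likelihood decoding [3, Theorem 5.1]. At high rates on symmetric channels this is the best possible [4], [5]. The question is whether it can be done with a decoder whose workload is itself stable.

Sequential decoding has been used for this purpose [6], [7], but its mean computation is unbounded above the cutoff rate [8], [9]. Sukhavasi and Hassibi obtained efficient decoders for erasure channels, where decoding is linear algebra [10]. Falconer's hybrid scheme [11] and concatenated codes [12], [13] operate above the cutoff rate, but their efficient decoders are only known to give smaller exponents. Thommesen showed that concatenated block codes do attain $E_r(R)$ under maximum-likelihood decoding [14]. Recent explicit constructions [16], [17] of Schulman's tree codes [15] have a different aim, namely constant rate and distance.

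This paper shows that the full exponent $E_r(R)$ is compatible with a stable workload at all rates below capacity. To my knowledge, this was not previously known above the cutoff rate, even for the binary symmetric channel.

The algebraic starting point is the hidden-derivative interpolation of Brakensiek, Chen, Putterman, Zhang and Zheng [18], developed further in [19], [20]. Those papers decode a long Reed–Solomon code from lists of bounded size by finding a differential equation and solving it. A recent preprint also gives subexponential list decoding of LDPC block codes up to capacity [21].

An anytime code must make the same redundancy serve all delays at once. The construction below does this with a Reed–Solomon code of *fixed* length, interleaved to unbounded depth, and with exponentially large lists. A single differential equation then has far too many solutions to enumerate. The new step is to use the equations only to reject. A covering argument turns the existence of one nonzero equation into a nearly optimal bound on false acceptance.

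Section II gives the model and the results, and Section III illustrates them. Section IV constructs the test, and Section V builds the code around it. Two shorter arguments are in the appendices.

## II. The model and main results

Logarithms are natural. The channel $W(z|x)$ is memoryless, with finite alphabets and capacity $C$. As in [22],

$$E_0(\rho,q)=-\ln\sum_z\Big(\sum_x q(x)W(z|x)^{\frac1{1+\rho}}\Big)^{1+\rho},\qquad E_r(R)=\max_{0\le\rho\le1,\;q}\,[E_0(\rho,q)-\rho R].$$

The cutoff rate is $R_0=\max_q E_0(1,q)$.

### A. Anytime codes and their cost

**Definition 2.1.** In a rate-$R$ anytime code, message bit $j$ reaches the encoder at time $j\ln 2/R$. The encoder is causal and has no feedback. The decoder keeps an estimate of every bit and may revise it. As allowed in [2], the two share randomness that is independent of the channel.

The code has *reliability* $\alpha$ if there is a $K$ such that, for every message sequence and all $t,d$,

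$$P\big(\text{some bit that arrived by time } t-d \text{ is wrong at time } t\big)\le Ke^{-\alpha d}.$$

Computation is counted on a random-access machine. Unit cost is charged for an operation in a fixed finite field, an integer addition or comparison, a memory access, and reading a shared random symbol. The decoder updates its estimates in place.

### B. Main results

**Theorem 2.1.** Let $0<R<C$, $0<\alpha<E_r(R)$ and $1\le\mu<\infty$. There is a rate-$R$ anytime code with reliability $\alpha$, and a constant $K$, such that at every time $t$:

1. the encoder makes at most $K\ln^3(t+2)$ operations;
2. the decoder makes at most $V_t\ln^3(t+2)$ operations, where $E[V_t^\mu]\le K$ for every message sequence.

In particular, the first $t$ steps have expected total cost $O(t\log^3t)$.

The exponent is optimal in the following sense. Without feedback, the delay exponent of an output-symmetric channel cannot exceed the sphere-packing exponent [4], [5]. That exponent equals $E_r(R)$ above the critical rate, and the critical rate is at most $R_0$ [22]. On such channels, Theorem 2.1 is therefore optimal at every rate beyond the reach of sequential decoding.

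**Corollary 2.1.** Let $\vec X_{t+1}=A\vec X_t+\vec\xi_t$, where $\vec X_0=0$ and the disturbance is any sequence with $\|\vec\xi_t\|\le\Omega$. Let $A$ have eigenvalues $\lambda_i$ and spectral radius $\lambda>1$, and let $\eta>0$ satisfy

$$\eta\ln\lambda<E_r\Big(\sum_{|\lambda_i|>1}\ln|\lambda_i|\Big).$$

Then the state can be tracked across the channel, without feedback, with a uniformly bounded $\eta$-th moment of error. The cost bounds of Theorem 2.1 hold, counting real arithmetic on states at unit cost. If the plant has a stabilizable control input whose values the observer knows, it can also be $\eta$-stabilized.

The proof rests on a statement about polynomials. Fix a prime $p$ and integers $k,s$. An *instance* is a family of lists $S=(S_a)_{a\in\mathbb F_p}$ with $S_a\subseteq\mathbb F_p^s$. A *solution* is a vector $F\in\mathbb F_p[X]^s$ of polynomials of degree less than $k$ with $F(a)\in S_a$ for all $a$. Write $S+z$ for the instance $(S_a+z_a)$.

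**Theorem 2.2.** There is an absolute constant $c_0$ with the following property. For every sufficiently large prime $p$ and $p/\ln p\le k<p$, there are a constant $K$ and a deterministic test such that, for all $s\ge1$ and all instances $S$:

1. The test takes at most $Ke^{c_0ps}$ operations.
2. It accepts if $S$ has a solution.
3. If the $z_a$ are independent and uniform in $\mathbb F_p^s$ on a fixed set of at least $p-k$ positions, and zero elsewhere, then

$$P(S+z\text{ is accepted})\le K\,(c_0\ln p)^{ps}\;p^{-(p-k)s}\prod_a|S_a|. \tag{1}$$

The quantity $p^{-(p-k)s}\prod_a|S_a|$ is the expected number of solutions of $S+z$. A word in $(\mathbb F_p^s)^p$ has $ps\ln p$ nats. Relative to this length, the exponents of the running time and of the extra factor in (1) both tend to zero as $p$ grows.

Below, $K$ denotes constants that may change from line to line. They may depend on $p$, but not on $s$, the time, the delay or the message. **The constants $c_0,c_1,c_2$ do not depend on $p$.**

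## III. A high-rate example

It is observed in [2] that spreading instability over many modes lowers the reliability a plant needs. The same effect pushes the usable rates toward capacity, which is where decoding is hard.

Take a binary symmetric channel with crossover probability $0.1$, and measure in bits for this section only. Then $C\approx0.531$ and $R_0\approx0.322$. Consider mean-square tracking of a plant with 100 eigenvalues of magnitude $2^{0.0042}$. Corollary 2.1 asks for rate $0.42$ and reliability above $0.0084$. Taking $\rho=0.2$ gives

$$E_r(0.42)\ge0.0946-0.084=0.0106,$$

so the channel is good enough.

The rate is well above $R_0$, so sequential decoding has unbounded mean workload. Corollary 2.1 tracks this plant with any prescribed moment of $V_t$ bounded. As the number of equal modes grows, the admissible total rate tends to $C$.

## IV. The test: proof of Theorem 2.2

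The proof has three stages. We define algebraic certificates, show that small lists have a nontrivial certificate, and then amplify this fact. Throughout,

$$\nu=\Big\lfloor \frac{p}{2\ln p}\Big\rfloor,\qquad \Delta=\lfloor ks\nu(\ln\nu+4)\rfloor .$$

For large $p$ we have $2\le\nu<k$, $\ \nu(\ln\nu+4)<p$, $\ p^{\nu+1}\le e^p$ and $p/\nu\le3\ln p$.

### A. Certificates

Let $F^{[l]}$ be the $l$-th Hasse derivative, defined by $F(X+T)=\sum_lF^{[l]}(X)T^l$. Write

$$JF=(F,F^{[1]},\dots,F^{[\nu]}).$$

With $T=a-X$, the definition gives

$$F(X)=F(a)-\sum_{l=1}^{\nu}F^{[l]}(X)T^l-E_{F,a}(X)\,T^{\nu+1} \tag{2}$$

for some polynomial vector $E_{F,a}$.

Let each of $Y_0,\dots,Y_{\nu+1}$ be a vector of $s$ variables. A *certificate* for $S$ is a polynomial $Q(X,Y_0,\dots,Y_\nu)$ over $\mathbb F_p$ with two properties.

* Its weighted degree is at most $\Delta$, where $X$ has weight $1$ and every other variable has weight $k$.
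* There are integers $m_a\ge0$ with $\sum_am_a=\Delta+1$ such that, for all $a$ and all $y\in S_a$,

$$Q\Big(a-T,\ y-\sum_{l=1}^{\nu+1}Y_lT^l,\ Y_1,\dots,Y_\nu\Big)\equiv0\pmod{T^{m_a}} \tag{3}$$

as a polynomial in $T,Y_1,\dots,Y_{\nu+1}$.

Condition (3) is the vector form of the hidden-derivative condition of [18]. The multiplicities depend on the position, as in Koetter–Vardy decoding [23].

Define

$$\mathcal J(S)=\{\,j\in\mathbb F_p^{s(\nu+1)}:\ Q(0,j)=0\text{ for every certificate }Q\text{ for }S\,\}.$$

**The test accepts if and only if $\mathcal J(S)$ is nonempty.**

**Lemma 4.1.**

(a) If $F$ is a solution of $S$, then $JF(0)\in\mathcal J(S)$.

(b) If $S_a\subseteq S'_a$ for all $a$, then $\mathcal J(S)\subseteq\mathcal J(S')$.

(c) If $G\in\mathbb F_p[X]^s$ has degree less than $k$, and $S+G$ denotes $(S_a+G(a))$, then $\mathcal J(S+G)=\mathcal J(S)+JG(0)$.

*Proof:* (a) For any certificate $Q$, the polynomial $Q(X,JF(X))$ has degree at most $\Delta$. By (2) and (3), it vanishes to order at least $m_a$ at each $a$. These orders sum to $\Delta+1$, so it is zero.

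(b) Every certificate for $S'$ is a certificate for $S$.

(c) Given a certificate $Q$ for $S$, put $\widetilde Q(X,Y)=Q(X,Y-JG(X))$. Its weighted degree is at most $\Delta$. By (2) for $G$, the expression (3) for $\widetilde Q$ at $y+G(a)$ is obtained from the expression (3) for $Q$ at $y$ by the substitutions

$$Y_l\mapsto Y_l-G^{[l]}(a-T)\quad(1\le l\le\nu),\qquad Y_{\nu+1}\mapsto Y_{\nu+1}-E_{G,a}(a-T).$$

These preserve divisibility by $T^{m_a}$, so $\widetilde Q$ is a certificate for $S+G$. Replacing $G$ by $-G$ inverts this correspondence. $\square$

Part (a) proves claim 2 of the theorem.

For claim 1, note that a certificate has total degree less than $ps$ in at most $ps$ variables $Y$. It therefore has at most $(\Delta+1)4^{ps}$ coefficients. The same bound holds for the number of linear equations imposed by one congruence (3). There are at most $p^{s+1}$ pairs $(a,y)$, at most $(\Delta+2)^p$ choices of $(m_a)$, and at most $e^{ps}$ points $j$. Also $\Delta\le p^2s$.

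For each $(m_a)$, compute a basis of the solution space by Gaussian elimination and evaluate it at every point $(0,j)$. This takes at most $Ke^{c_0ps}$ operations.

### B. Small lists exclude at least one point

The count below follows the idea in [18] of bounding a derivative weight. Interleaving allows it to be done with a generating function.

**Lemma 4.2.** If the lists are nonempty and

$$\prod_a|S_a|\le \Lambda_0:=\nu^{(p-k)s}\,e^{-6ps}\,(6sp^3)^{-p},$$

then $\mathcal J(S)\ne\mathbb F_p^{s(\nu+1)}$.

*Proof:* Define the *order* of a monomial by giving each variable in $Y_l$ weight $l$. Put

$$\Phi=\prod_{l=1}^{\nu}(1-e^{-l/\nu})^{-1}.$$

*Unknowns.* Let $\kappa_1,\dots,\kappa_\nu$ be independent, with $P(\kappa_l=x)$ proportional to $e^{-lx/\nu}$ for $x=0,1,\dots$. Then $E\kappa_l\le\nu/l$ and $\operatorname{Var}\kappa_l\le(\nu/l)^2$. Their sum has mean at most $\nu(\ln\nu+1)$ and variance at most $2\nu^2$. By Chebyshev's inequality,

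$$P\Big(\sum_l\kappa_l\le\nu(\ln\nu+3)\Big)\ge\tfrac12 .$$

Call a monomial in $Y_1,\dots,Y_\nu$ *small* if, in each of the $s$ coordinates, its $\nu$ exponents sum to at most $\nu(\ln\nu+3)$. The last inequality shows that the sum of $e^{-\text{order}/\nu}$ over small monomials is at least $(\Phi/2)^s$. Their orders take at most $sp^2$ values. Hence some order $w$ is shared by at least $(\Phi/2)^se^{w/\nu}/(sp^2)$ of them.

Multiply these by all monomials in $Y_0$ whose exponents are less than $\nu$. We seek $Q$ in the span of the products, so $Q$ does not involve $X$. This span has dimension at least

$$\frac{(\nu\Phi/2)^s\,e^{w/\nu}}{sp^2}. \tag{4}$$

Its members have weighted degree at most $\Delta$ and degree less than $p$ in each variable.

*Equations.* After the substitution in (3), every term is $T^r$ times a monomial in $Y_1,\dots,Y_{\nu+1}$ of order exactly $w+r$. So the number of equations for one pair $(a,y)$ is at most the number of such monomials of order less than $w+m_a$. The sum of $e^{-\text{order}/\nu}$ over all monomials in these variables is

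$$\Phi^s\big(1-e^{-(\nu+1)/\nu}\big)^{-s}\le(2\Phi)^s .$$

The number of equations for one pair is therefore at most

$$(2\Phi)^s\,e^{(w+m_a)/\nu}, \tag{5}$$

and it is zero if $m_a=0$.

*Multiplicities.* Choose

$$m_a=\max\Big\{0,\ \Big\lfloor\nu\ln\frac{(\nu/4)^s}{2sp^3|S_a|}\Big\rfloor\Big\}.$$

Summing (5) over all $(a,y)$ with $m_a>0$ gives at most half of (4). So a nonzero $Q$ satisfies all the congruences. Moreover, the hypothesis on the lists gives

$$\sum_am_a\ge\nu\big[ks\ln\nu+(6-\ln4)ps+p\ln3\big]-p>ks\nu(\ln\nu+4).$$

Lower the $m_a$ until their sum is $\Delta+1$. Then $Q$ is a certificate. Since its degree in each variable is less than $p$, it is nonzero at some point of $\mathbb F_p^{s(\nu+1)}$. $\square$

### C. From one excluded point to rejection

Lemma 4.2 excludes only one point, but it does so for *every* family of small lists. To exploit this, we enlarge the lists using the following form of the random covering argument.

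**Lemma 4.3.** Let $\mathbb G$ be a nontrivial finite abelian group, and let $U\subseteq\mathbb G^r$ have density $\pi>0$. There are sets $M_1,\dots,M_r\subseteq\mathbb G$ such that every translate of $M_1\times\dots\times M_r$ meets $U$, and

$$\prod_i|M_i|\le\frac{\Gamma^r}{\pi},\qquad\Gamma=2(1+\log_2|\mathbb G|)(1+r\ln|\mathbb G|).$$

*Proof:* See Appendix I.

We can now prove claim 3. If some list is empty, then $Q=1$ is a certificate and the test rejects. So assume that all lists are nonempty.

By Lemma 4.1(c), adding an independent, uniformly random $G$ of degree less than $k$ does not affect acceptance. The values of $G$ at any $k$ positions are independent and uniform. We may therefore assume that all $p$ shifts $z_a$ are independent and uniform.

Let $U=\{z:0\in\mathcal J(S+z)\}$, and let $\pi$ be its density. Every point $j$ equals $JG(0)$ for some $G$ of degree at most $\nu<k$. By Lemma 4.1(c), each $j$ thus lies in $\mathcal J(S+z)$ with the same probability $\pi$. Hence

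$$P(S+z\text{ is accepted})\le p^{s(\nu+1)}\pi\le e^{ps}\pi. \tag{6}$$

Suppose $\pi>0$. Apply Lemma 4.3 with $\mathbb G=\mathbb F_p^s$ and $r=p$, and set $S'_a=S_a+M_a$.

Take any $G$ of degree at most $\nu$. The translate $\prod_a(M_a-G(a))$ contains some $z\in U$. For this $z$ we have $S_a+z_a\subseteq S'_a-G(a)$ for every $a$. By Lemma 4.1(b) and (c),

$$0\in\mathcal J(S'-G)=\mathcal J(S')-JG(0).$$

Since $G$ was arbitrary, $\mathcal J(S')$ is the whole space. Lemma 4.2 now forces

$$\Lambda_0<\prod_a|S'_a|\le\frac{\Gamma^p}{\pi}\prod_a|S_a| .$$

For fixed $p$, the factor $\Gamma^p(6sp^3)^p$ is a polynomial in $s$, so it is at most $Ke^{ps}$. Substituting the resulting bound on $\pi$ into (6) gives

$$P(S+z\text{ is accepted})\le Ke^{8ps}\,\nu^{-(p-k)s}\prod_a|S_a|.$$

Since $p/\nu\le3\ln p$, this implies (1) when $c_0\ge3e^8$. Theorem 2.2 is proved. $\square$

## V. The code: proof of Theorem 2.1

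As in Falconer's scheme [11], a Reed–Solomon code runs across parallel streams. Each stream is then scrambled, so that one wrong symbol shifts a long stretch of its future by a random vector. This supplies the shifts that Theorem 2.2 requires.

### A. The metric and the parameters

Choose $\rho\in(0,1]$ and $q$ with $E_0(\rho,q)>\rho R+\alpha$. Discard the inputs with $q(x)=0$ and the outputs that then cannot occur. Gallager's tilted likelihood ratio is

$$\omega(x,z)=\frac{W(z|x)^{1/(1+\rho)}}{\sum_{x'}q(x')W(z|x')^{1/(1+\rho)}} .$$

It satisfies $\sum_xq(x)\omega(x,z)=1$, and $E\,\omega^{-\rho}=e^{-E_0(\rho,q)}$ under $q\times W$.

For a small rational $\delta>0$, let $\iota(x,z)$ be $\ln((1-\delta)\omega(x,z)+\delta)$ rounded down to a multiple of $\delta$. Then $\iota$ is finite and $\iota\ge\ln\omega+\ln(1-\delta)-\delta$. We can therefore fix $\delta,\epsilon,\beta>0$ such that

$$|\iota|\le\beta,\qquad\sum_xq(x)e^{\iota(x,z)}\le1,\qquad E\,e^{-\rho\iota}\le e^{-(\rho R+\alpha+4\epsilon)} . \tag{7}$$

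Put $\gamma=R+\alpha+\epsilon$, decreasing $\epsilon$ so that $\gamma$ is rational. None of these choices involves $p$.

Now take a large prime $p$ and set

$$b=\lfloor\sqrt{\ln p}\rfloor,\qquad n=pb,\qquad k=\lceil nR/\ln p\rceil+1 .$$

For large $p$ we have $p/\ln p\le k<p$, $\ b\ge\max(5,1/\epsilon)$ and $p\,(\min_xq(x))^b\ge1$.

The last inequality lets us fix a map $\phi$ from $\mathbb F_p$ to input words of length $b$ under which each word $\mathbf x$ has at most $\lceil p\,q^b(\mathbf x)\rceil\le2p\,q^b(\mathbf x)$ preimages.

### B. The encoder

Time is divided into *frames* of $n$ channel uses. In the rest of this section, $t$ counts frames.

Since $p^k\ge2e^{nR}$, the bits that arrived during the preceding frame can select a polynomial $f_t$ of degree less than $k$. The codeword of frame $t$ is $c_{t,a}=f_t(a)$, $a\in\mathbb F_p$. The sequence $(c_{t,a})_{t\ge1}$ is *stream* $a$.

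For each power of two $L\ge1$ and each $j\ge0$, define a block of frames and its *target*:

$$B=(jL,\,(j+1)L],\qquad B^+=((j+2)L,\ (j+2+b)L].$$

Spreading dyadic blocks over later times is a device of Evans, Klugerman and Schulman (see [16, Section 7.1]).

For every stream $a$ and block $B$, the shared randomness contains an independent uniform Toeplitz matrix $H_{a,B}:\mathbb F_p^B\to\mathbb F_p^{B^+}$. For fixed $x\ne0$, the vector $H_{a,B}x$ is uniform. Indeed, each successive coordinate involves a new entry of the matrix with a nonzero coefficient.

The shared randomness also contains independent uniform symbols $r_{t,a}$. The encoder computes

$$v_{t,a}=c_{t,a}+r_{t,a}+\sum_{B:\,t\in B^+}(H_{a,B}\,v_{B,a})_t \tag{8}$$

and sends the $p$ words $\phi(v_{t,a})$ during frame $t$.

*Cost.* A product $H_{a,B}v_{B,a}$ is a polynomial multiplication, and takes $O(L\log L\log\log L)$ operations [24]. Spread this work over the $L$ frames between $B$ and $B^+$. At frame $t$ there are $O(\log t)$ active scales. In each stream, every scale has at most one product in progress and contributes at most $b$ terms to (8). A frame therefore costs at most $K\ln^3(t+2)$, which proves claim 1.

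The decoder can run the same computation along any hypothesized stream. By logging overwritten memory, it can also undo a step at the same cost.

*Distribution.* For any fixed message and matrices, (8) is a causal bijection between $r$ and $v$. So the $v_{t,a}$ are independent, uniform, and independent of the matrices. Let $\mathcal F$ be generated by $v$ and the channel outputs. **Given $\mathcal F$, the matrices are still independent and uniform.**

If another symbol sequence $c'$ is scrambled to $v'$, subtracting the two versions of (8) gives

$$c'_{t,a}=c_{t,a}+(v'-v)_{t,a}-\sum_{B:\,t\in B^+}\big(H_{a,B}(v'-v)_{B,a}\big)_t. \tag{9}$$

For $x\in\mathbb F_p$, let $g_{t,a}(x)$ be the sum of $\iota$ between $\phi(x)$ and the $b$ outputs received for stream $a$ in frame $t$. The *metric* of a path over a range of frames is the sum of $g$ along its scrambled symbols.

Let $G^*(i,t)$ be the metric of the true path over frames $i,\dots,t$, and write $D=t-i+1$. By (7), the choice of $\phi$, and $b\ge1/\epsilon$,

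$$|g_{t,a}|\le\beta b,\qquad\sum_{x\in\mathbb F_p}e^{g_{t,a}(x)}\le2p,\qquad E\,e^{-\rho G^*(i,t)}\le e^{-(\rho R+\alpha+3\epsilon)nD}. \tag{10}$$

### C. Deciding one frame

Suppose $D\ge3$ and that estimates of the frames before $i$ are given. The procedure $\mathrm{Decide}(i,t)$ estimates frame $i$ as follows.

Let $L\ge1$ be the least power of two with $bL\ge D$, and let $B$ be the block of length $L$ that contains $i$. Split the frames $i,\dots,t$ into a *head*, consisting of the $h$ frames that precede $B^+$, and a *tail* of $s=D-h$ frames. Then

$$h\le2L\le\max(2,\,4D/b)<D. \tag{11}$$

So $s\ge1$. The tail lies inside $B^+$ because $s\le bL$.

A *candidate* is a pair $(u,\theta)$. Here $u$ is one of the $p^{kh}$ sequences of codewords for the head. The vector $\theta=(\theta_a)$ consists of multiples of $\delta$ in $[-\beta bD,\beta bD]$. The *value* of the candidate is $\sum_a\theta_a$.

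Let $S_a\subseteq\mathbb F_p^s$ be the set of tails for stream $a$ that, following the given past and $u$, give that stream a metric of at least $\theta_a$ over frames $i,\dots,t$. The candidate *survives* if the test of Theorem 2.2 accepts $(S_a)$.

The procedure finds a surviving candidate of largest value and returns its codeword for frame $i$.

Any actual sequence of codewords for frames $i,\dots,t$ gives a surviving candidate whose value is its metric. To see this, take its head and its $p$ stream metrics. Its tail is then a solution of $(S_a)$.

Let $\Lambda(i,t)$ be the largest value of a surviving candidate that is wrong at frame $i$, when the procedure is given the *true* past. This quantity does not depend on any earlier action of the decoder. The next lemma says that it obeys essentially the same bound as the best wrong metric in a fully random code.

**Lemma 5.1.** If $p$ is large enough, then for all $i,t$ with $D\ge3$ and all real $x$,

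$$P(\Lambda(i,t)\ge x\mid\mathcal F)\le Ke^{(R+\epsilon)nD-x}.$$

*Proof:* Fix a candidate that is wrong at frame $i$. Its codeword there differs from the true one on a set $I$ of at least $p-k+1$ streams. Condition on $\mathcal F$ and on all matrices except the $H_{a,B}$ with $a\in I$, where $B$ is the block chosen above.

The excepted matrices act only on $B^+$. So (9) determines the scrambled head $v'$. In each stream, the set of *scrambled* tails that meet the threshold $\theta_a$ is then determined as well. Scrambling is a bijection, so (10) gives

$$|S_a|\le(2p)^s\,e^{\beta bh-\theta_a}.$$

For $a\notin I$, the list $S_a$ is fixed by the conditioning. For $a\in I$, equation (9) shows that $S_a$ is a fixed set translated by the restriction to the tail of

$$-H_{a,B}(v'-v)_{B,a}.$$

The two paths agree before frame $i$, so $(v'-v)_{i,a}=u_{i,a}-c_{i,a}\ne0$ for $a\in I$. These translations are therefore independent and uniform. By (1), the candidate survives with conditional probability at most

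$$K(2c_0\ln p)^{ps}\,p^{ks}\,e^{\beta nh-\sum_a\theta_a}.$$

Sum over the $p^{kh}$ heads and the at most $(1+2\beta bD/\delta)^p$ threshold vectors of value at least $x$. Using (11), we get

$$P(\Lambda(i,t)\ge x\mid\mathcal F)\le KD^p\exp\Big\{nD\Big[\frac{k\ln p}{n}+\frac{\ln(2c_0\ln p)+4\beta}{b}\Big]-x\Big\}.$$

The bracket tends to $R$ as $p\to\infty$. Take $p$ so large that it is at most $R+\epsilon/2$, and use $D^p\le Ke^{\epsilon nD/2}$. $\square$

### D. The decoder and its reliability

Running $\mathrm{Decide}$ on every old frame would be too expensive. The decoder runs it only as far back as its current path fits the channel outputs poorly. At the end of frame $t$ it does the following.

1. Append the zero codeword to the current path.
2. Find the smallest $i_0$ such that the metric of this path over frames $i_0,\dots,t$ is less than $\gamma n(t-i_0+1)$. If there is none, put $i_0=t$.
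3. For $i=i_0,\dots,t-2$ in order, replace the estimate of frame $i$ by $\mathrm{Decide}(i,t)$, using the current estimates of earlier frames. Then recompute the scrambled path and its metrics from $i_0$ onward.

Let $N_t$ be the number of frames from the first wrong one through frame $t$, after this update. Put $N_t=0$ if no frame is wrong.

**Proposition 5.1.** For all $t$ and all $x\ge0$, $\ P(N_t\ge x)\le Ke^{-\alpha nx}$.

*Proof:* Suppose the first wrong frame is $i$, with $D=t-i+1\ge3$. There are two cases.

* If $i\ge i_0$, then $\mathrm{Decide}(i,t)$ was given the true past and erred. The true path supplies a surviving candidate, so $\Lambda(i,t)\ge G^*(i,t)$.
* If $i<i_0$, then the path in step 2 also had its first error at $i$. Its metric over frames $i,\dots,t$ was at least $\gamma nD$. It supplies a surviving candidate, so $\Lambda(i,t)\ge\gamma nD$.

By Lemma 5.1 and the definition of $\gamma$, the second event has probability at most $Ke^{-\alpha nD}$.

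For the first event, note that $G^*(i,t)$ is $\mathcal F$-measurable. Lemma 5.1, the inequality $\min(1,y)\le y^\rho$, and (10) give

$$P\big(\Lambda(i,t)\ge G^*(i,t)\big)\le Ke^{\rho(R+\epsilon)nD}\,E\,e^{-\rho G^*(i,t)}\le Ke^{-\alpha nD}.$$

Sum over $D\ge x$, and enlarge $K$ to cover $x<3$. $\square$

Framing adds only a bounded delay. So the code has reliability $\alpha$ in the sense of Definition 2.1.

### E. The workload

Let $D_t=t-i_0+1$ be the depth of the update.

**Proposition 5.2.** There are $c_1,c_2>0$, independent of $p$, such that

$$P(D_t=D)\le Ke^{-c_1pbD},$$

and the update takes at most $Ke^{c_2pD_t}\ln^3(t+2)$ operations.

*Proof:* The path in step 2 is correct except in its last $N_{t-1}+1$ frames. Its metric over the last $D$ frames is therefore at least

$$G^*(t-D+1,t)-2\beta n(N_{t-1}+1).$$

If $D_t=D\ge2$, that metric is less than $\gamma nD$. It follows that

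$$G^*(t-D+1,t)<(\gamma+\epsilon)nD\qquad\text{or}\qquad N_{t-1}+1>\frac{\epsilon D}{2\beta}.$$

Since $\rho(\gamma+\epsilon)\le\rho R+\alpha+2\epsilon$, Markov's inequality and (10) bound the probability of the first event by $e^{-\epsilon nD}$. Proposition 5.1 bounds that of the second by $Ke^{-\alpha\epsilon nD/(2\beta)}$. As $n=pb$, the first claim holds with

$$c_1=\min\{\epsilon,\ \alpha\epsilon/(2\beta)\}.$$

To perform step 2, store the numbers

$$\sigma_j=(\text{metric over frames }1,\dots,j)-\gamma nj,\qquad\sigma_0=0,$$

together with their running maxima. The index $i_0-1$ is the first at which the running maximum exceeds $\sigma_t$, if there is one. Running maxima are nondecreasing, so a backward scan finds it in $O(D_t)$ operations.

Step 3 makes fewer than $D_t$ calls to $\mathrm{Decide}$. Consider one call, of depth $D\le D_t$.

* By (11) and $k\ln p\le(R+1)n$, there are at most $Ke^{4(R+1)pD}$ heads.
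* There are at most $KD^p$ threshold vectors.
* For each candidate, the lists are built one stream at a time, using at most $KDp^D$ scrambler steps.
* Each test takes at most $Ke^{c_0pD}$ operations.

Any polynomial in $D$ is at most $Ke^{pD}$, and $p^D\le e^{pD}$. So the second claim holds with $c_2=c_0+4(R+1)+2$. $\square$

The exponent of the cost is proportional to $p$, while the exponent of the probability is proportional to $pb$. Take $p$ so large that also $b>\mu c_2/c_1$. Then, uniformly in $t$ and the message,

$$E\,e^{\mu c_2pD_t}\le K\sum_{D\ge1}e^{-(c_1b-\mu c_2)pD}<\infty .$$

Charging each update to the last channel use of its frame proves claim 2. Theorem 2.1 is proved. $\square$

## VI. Conclusions

The cutoff rate does not limit the anytime reliability that can be had with a stable workload. The random-coding exponent is attainable at all rates below capacity, with polylogarithmic expected work per step and with any prescribed moment of that work controlled. For output-symmetric channels without feedback, at rates above the critical rate, this computational requirement costs nothing in exponent.

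The result has three limitations.

* The constants are enormous, because $p$ must be very large. The construction is not a practical design.
* As with sequential decoding, the workload is random, and each update is assumed to finish before its output is used. No polynomial worst-case bound on an update is claimed.
* The code uses shared randomness.

It is left open whether the same exponent can be attained by an explicit code, or with a polynomial worst-case bound on every step.

## Appendix I: Proof of Lemma 4.3

Use induction on $r$. The case $r=0$ is trivial, and $\Gamma$ increases with $r$.

For each prefix in $\mathbb G^{r-1}$, its *fiber* is the set of last coordinates that complete it to a point of $U$. Sort the nonempty fibers by size into the ranges $[2^j,2^{j+1})$. There are at most $1+\log_2|\mathbb G|$ ranges. Choose the one that accounts for the most points of $U$.

Let $U'$ be the corresponding set of prefixes, let $\pi'$ be its density, and put $\sigma=2^j/|\mathbb G|$. Then

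$$\pi\le2(1+\log_2|\mathbb G|)\,\sigma\pi' .$$

Form $M_r$ from $N=\lceil r\ln|\mathbb G|/\sigma\rceil$ independent uniform points. A given translate of $M_r$ misses a given fiber over $U'$ with probability at most $(1-\sigma)^N<|\mathbb G|^{-r}$. There are at most $|\mathbb G|^r$ such pairs. So for some choice of $M_r$, every translate meets every one of these fibers. Its size satisfies

$$|M_r|\le\frac{1+r\ln|\mathbb G|}{\sigma}\le\frac{\Gamma\pi'}{\pi}.$$

The induction hypothesis for $U'$ gives $M_1,\dots,M_{r-1}$, with product of sizes at most $\Gamma^{r-1}/\pi'$. Any translate of the full product then contains a prefix in $U'$ together with a last coordinate in its fiber. $\square$

## Appendix II: Proof of Corollary 2.1

This is the reduction of [1], [2], repeated here to account for its cost. Write $R_A=\sum_{|\lambda_i|>1}\ln|\lambda_i|$. By continuity of $E_r$, choose $R>R_A$, $\bar\lambda>\lambda$ and $\alpha$ such that

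$$\eta\ln\bar\lambda<\alpha<E_r(R).$$

By the real Jordan form, the image of the unit ball under $A^m$ can be covered by $e^{mR_A+o(m)}$ balls of radius $1/2$. Fix $m$ so that their centers can be indexed by $\lfloor mR/\ln2\rfloor$ bits. Rescale the norm so that the disturbance accumulated over $m$ steps has size at most $1/2$.

The observer runs the recursion

$$\bar X_0=0,\qquad\bar X_{(j+1)m}=A^m\bar X_{jm}+\zeta_j,$$

where $\zeta_j$ is a center within distance $1/2$ of $A^m(\vec X_{jm}-\bar X_{jm})$. By induction, $\|\vec X_{jm}-\bar X_{jm}\|\le1$. The index of $\zeta_j$ is fed to the code of Theorem 2.1 during the next $m$ steps.

The estimator runs the same recursion with its current estimates of the indices, using zero for a missing or invalid index. Between multiples of $m$, it propagates its estimate $\widehat X_t$ by $A$.

If all bits older than $d$ steps are correct, the tracking error is at most $K\bar\lambda^d$. Hence

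$$E\|\vec X_t-\widehat X_t\|^\eta\le K\sum_{d\ge0}\bar\lambda^{\eta d}e^{-\alpha d}<\infty .$$

The recursion needs to be redone only over the frames that the decoder has just revisited, so the cost bounds are preserved.

Finally, suppose there is an input $B_u\vec U_t$ known to the observer. Both sides subtract its effect and track as above. Choose a gain $F_u$ that makes $A+B_uF_u$ stable, and put $\vec U_t=F_u\widehat X_t$. Then

$$\vec X_{t+1}=(A+B_uF_u)\vec X_t-B_uF_u(\vec X_t-\widehat X_t)+\vec\xi_t .$$

This is a stable system whose input has a uniformly bounded $\eta$-th moment, so its state has one too. $\square$

## References

[1] A. Sahai and S. Mitter, "The necessity and sufficiency of anytime capacity for stabilization of a linear system over a noisy communication link, Part I: scalar systems," *IEEE Trans. Inf. Theory*, 2006.

[2] A. Sahai and S. Mitter, same title, "Part II: vector systems," arXiv:cs/0610146.

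[3] A. Sahai and S. Mitter, "Source coding and channel requirements for unstable processes," arXiv:cs/0610143.

[4] M. S. Pinsker, "Bounds on the probability and of the number of correctable errors for nonblock codes," *Probl. Peredachi Inf.*, 1967.

[5] A. Sahai, "Why block length and delay behave differently if feedback is present," arXiv:cs/0610138.

[6] A. Sahai and H. Palaiyanur, "A simple encoding and decoding strategy for stabilization over discrete memoryless channels," *Proc. Allerton Conf.*, 2005.

[7] A. Khina, W. Halbawi and B. Hassibi, "(Almost) practical tree codes," arXiv:1606.02463.

[8] I. M. Jacobs and E. R. Berlekamp, "A lower bound to the distribution of computation for sequential decoding," *IEEE Trans. Inf. Theory*, 1967.

[9] E. Arıkan, "An inequality on guessing and its application to sequential decoding," *IEEE Trans. Inf. Theory*, 1996.

[10] R. T. Sukhavasi and B. Hassibi, "Error correcting codes for distributed control," arXiv:1112.4236.

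[11] D. D. Falconer, "A hybrid coding scheme for discrete memoryless channels," *Bell Syst. Tech. J.*, 1969.

[12] G. D. Forney, *Concatenated Codes*, MIT Press, 1966.

[13] E. L. Blokh and V. V. Zyablov, *Linear Concatenated Codes*, Nauka, 1982.

[14] C. Thommesen, "Error-correcting capabilities of concatenated codes with MDS outer codes on memoryless channels with maximum-likelihood decoding," *IEEE Trans. Inf. Theory*, 1987.

[15] L. J. Schulman, "Coding for interactive communication," *IEEE Trans. Inf. Theory*, 1996.

[16] S. Dittmer and R. Ostrovsky, "Explicit O(1) tree code," arXiv:2611.35200.

[17] H. Wang, "Explicit asymptotically good linear tree codes with efficient decoding," arXiv:2612.00857.

[18] J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang and K. Z. Zheng, "Algorithmic list decoding of Reed–Solomon codes up to capacity," arXiv:2609.08005.

[19] F. G. Jeronimo, "Algorithmic list decoding at capacity and optimal proximity gaps for Reed–Solomon codes," arXiv:2609.05870.

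[20] P. Harsha, M. Kumar and R. Saptharishi, "Reed–Solomon codes at capacity: algorithmic list-decoding and proximity gaps," arXiv:2610.08610.

[21] "List decoding binary LDPC codes up to capacity in subexponential time," arXiv:2612.45669.

[22] R. G. Gallager, *Information Theory and Reliable Communication*, Wiley, 1968.

[23] R. Koetter and A. Vardy, "Algebraic soft-decision decoding of Reed–Solomon codes," *IEEE Trans. Inf. Theory*, 2003.

[24] D. G. Cantor and E. Kaltofen, "On fast multiplication of polynomials over arbitrary algebras," *Acta Informatica*, 1991.
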